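\documentclass[runningheads,a4paper]{llncs}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\real}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\OPT}{OPT}
\allowdisplaybreaks

\begin{document}

\title{Black-Box Bayesian Truthfulness for Worst-Case Social Welfare
Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Bayesian Truthfulness for Worst-Case Approximation}
\institute{}
\maketitle

\begin{abstract}
A black-box reduction turns an approximation algorithm for social welfare into
a truthful mechanism without inspecting it. For single-parameter players,
Hartline and Lucier~\cite{HL} give such a reduction to Bayesian incentive
compatible (BIC) mechanisms. However, it only retains the average welfare over
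the prior, and they ask whether a worst-case approximation ratio can be
retained as well. We show that it can, up to a factor of $1+\epsilon$. For
independent values and an arbitrary feasibility constraint, we turn an
$\alpha$-approximation algorithm into an exactly BIC mechanism which is an
$\alpha(1+\epsilon)$-approximation on every valuation profile. The running
time is polynomial in the number of players, $\alpha$, $1/\epsilon$ and the
bit length of the values. For arbitrary finite type spaces, we obtain an
$\epsilon$-BIC mechanism which loses no welfare on any profile. Our method
carries the convex decomposition technique of Kraft, Fadaei and
Bichler~\cite{KFB} from allocations to incentive constraints.
\end{abstract}


\section{Introduction}

An approximation algorithm promises a good solution on every input. If the
input consists of private valuations, this promise is only useful when the
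players are willing to report them. For exact algorithms, VCG payments provide
the necessary incentives, but they generally fail for approximation
algorithms~\cite{NR}. A central question of algorithmic mechanism design is
therefore whether incentives can be added afterwards, by a reduction which
treats the algorithm as a black box and keeps its guarantee.

For dominant strategies, such reductions are known under structural
assumptions. Lavi and Swamy~\cite{LS} require a packing problem with an
integrality gap verifier, Dughmi and Roughgarden~\cite{DR} a packing problem
with an FPTAS, and Huang, Wang and Zhou~\cite{HWZ} a symmetric
single-parameter problem. For downward-closed single-parameter problems with
values between $1$ and $H$, Babaioff, Lavi and Pavlov~\cite{BLP} lose a factor
of $O(\log H)$. In general, Chawla, Immorlica and Lucier~\cite{CIL} prove that
every efficient reduction which is truthful in expectation degrades the
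worst-case ratio by a polynomial factor, even for single-parameter players.
Further impossibility results are due to Pass and Seth~\cite{PS} and
Suksompong~\cite{Suk}.

Bayesian incentive compatibility only asks that truthful reporting be optimal
on average over the types of the other players. Hartline and Lucier~\cite{HL}
achieve it for all single-parameter problems, and their result has been
extended to multi-parameter types~\cite{BH,HKM,DHKN}. These reductions replace
each report by a random surrogate and run the algorithm on the surrogates.
This preserves the expected welfare over the prior, but the outcome may be
poor for the profile which was actually reported. Hartline and Lucier give an
example of this effect and pose the following problem: ``Is there a
polynomial-time black-box reduction that turns any worst-case
$\beta$-approximation algorithm into a BIC mechanism that is also a worst-case
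$\beta$-approximation?'' The same problem, with an arbitrarily small loss
allowed, is marked as open in table~1 of~\cite{CIL}. To our knowledge, no
reduction with even a constant loss was known for general feasibility
constraints.

Our starting point is a technique which Kraft, Fadaei and Bichler~\cite{KFB}
developed to speed up the construction of Lavi and Swamy. To reach a target
point, they repeatedly pass the current residual vector to a verifier and
average its answer into a convex combination. The verifier does not have to
optimize. It only has to return a point on the correct side of a hyperplane.
Once the residual is small, a correction along the unit vectors removes it at
the cost of a factor of $1+\epsilon$. We apply this scheme to convex
combinations of entire allocation rules, each of which is at least as good as
the given algorithm on every profile. The residual now measures the violated
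incentive constraints. Since our target is a convex set, the iteration takes
the form of Blackwell's approachability procedure~\cite{Bla}. Describing a
rule by its interim values, as we do, follows Cai, Daskalakis and
Weinberg~\cite{CDW}.

In this work, we use this approach to solve the problem of Hartline and
Lucier. Our main result, theorem~\ref{thm:main}, converts an
$\alpha$-approximation algorithm for a single-parameter problem with any
feasibility constraint into an exactly BIC mechanism with worst-case ratio
$\alpha(1+\epsilon)$. As in~\cite{HL,CIL}, the welfare on a profile is the
expectation over the coins of the mechanism. If an incentive error of
$\epsilon$ is admissible, corollary~\ref{cor:eps} avoids any loss of welfare,
for arbitrary finite type spaces. Its running time is polynomial in the number
of types, a dependence which cannot be dropped even for average
welfare~\cite{GLT}. We also obtain exactly BIC mechanisms for separated
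multi-parameter types and for correlated priors. The main new component is the
verifier, which samples random walks through the space of profiles and solves
a linear program over the outcomes it encounters. We make no attempt to
optimize the exponents of the running time.


\section{Setting}

We consider $n$ players and a set $X$ of feasible outcomes. Each type
$t\in T_i$ of player $i$ is a valuation $t:X\to\real_{\geq0}$. The social
welfare of outcome $x$ for the profile $v=(v_1,\dots,v_n)$ is
$W(v,x)=\sum_i v_i(x)$. A \emph{rule} maps profiles to distributions over $X$,
and functions on $X$ are extended to distributions by taking expectations. A
\emph{mechanism} is a rule together with payments $p_i$.

The reduction does not know $X$. It may run a given, possibly randomized,
algorithm $\cA$ on any profile, evaluate types on known outcomes and draw
samples from the prior $D=D_1\times\dots\times D_n$. Each of these operations
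counts as one step, and so does a draw from an explicitly given distribution.

\begin{definition}\textbf{(Bayesian Incentive Compatibility)}
A mechanism $(\cR,p)$ is $\epsilon$-BIC if for all players $i$ and all types
$s,t\in T_i$
\[
\E\big[t(\cR(s,v_{-i}))-p_i(s,v_{-i})\big]\leq
\E\big[t(\cR(t,v_{-i}))-p_i(t,v_{-i})\big]+\epsilon .
\]
The expectation is over $v_{-i}\sim D_{-i}$ and all random choices of the
mechanism, including its samples. The mechanism is BIC if this holds for
$\epsilon=0$.
\end{definition}
We call a mechanism \emph{individually rational} if a truthful player never
has negative utility. In contrast to the incentives, our welfare guarantees do
not refer to the prior. In particular, they cover profiles of probability zero.

\begin{definition}\textbf{(Domination)}
Rule $\cR$ dominates $\cA$ if $W(v,\cR(v))\geq W(v,\cA(v))$ for every profile
$v$.
\end{definition}
In a \emph{single-parameter} problem, $X$ is a compact subset of $[0,1]^n$,
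and a player with value $v_i$ values outcome $x$ at $v_ix_i$. We assume
$v_i\in\{0\}\cup[1,H]$, so that $\log H$ corresponds to the bit length of the
values, and write $\OPT(v)=\max_{x\in X}v\cdot x$. The set $X$ does not have
to be downward-closed or contain the origin. Let $e^i$ denote the $i$th unit
vector.

\begin{definition}\textbf{(Approximation Algorithm)}\label{def:approx}
Algorithm $\cA$ is an $\alpha$-approximation if
$\alpha W(v,\cA(v))\geq\OPT(v)$ for all $v\in\real^n_{\geq0}$. It is
normalized if $\E[\cA(e^i)_i]\geq1/\alpha$ for all $i$.
\end{definition}
Normalization only fixes the units. It is automatic if
$\max_{x\in X}x_i=1$ for all $i$, for instance if $X\subseteq\{0,1\}^n$ and
every player can be served. If $\cA$ is deterministic, suitable units can
always be found. Indeed, $a_i=\cA(e^i)_i$ satisfies $x_i\leq\alpha a_i$ on
$X$. We discard the players with $a_i=0$, measure $x_i$ in multiples of
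$\alpha a_i$, and reuse the outcome $\cA(e^i)$ for all positive multiples of
$e^i$. This increases $\log H$ by at most $\log\max_{i,j}(a_i/a_j)$.

We will also replace $D$ by an explicit estimate. If each player has at most
$m$ types and $\hat D$ is the product of the empirical distributions of $r$
samples, then the expected total variation distance between $D$ and $\hat D$
is at most
\begin{equation}\label{eq:tv}
\frac12\sum_{i=1}^n\sum_{t\in T_i}\sqrt{\frac{D_i(t)}{r}}
\leq\frac n2\sqrt{\frac mr}.
\end{equation}


\section{Truthfulness with Epsilon Precision}

The first part of our reduction constructs a rule which dominates $\cA$ and
almost satisfies a given list of incentive constraints. In this section all
type spaces are finite, and $b(v)$ denotes an upper bound on $W(v,x)$ over all
$x\in X$. Since we later need constraints for several beliefs and at several
scales, we group them as follows.

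\begin{definition}\textbf{(Test)}
A test $k$ consists of a player $i$, a set $S_k\subseteq T_i$ of at least two
types, a distribution $\beta_k$ over the profiles of the other players, and a
scale $b_k>0$ such that $b_k\geq b(t,v_{-i})$ whenever $t\in S_k$ and
$\beta_k(v_{-i})>0$. We require that $\beta_k$ can be sampled and evaluated
efficiently.
\end{definition}
Given a list of tests, the \emph{gain vector} of a rule $\cR$ has one
component for each test $k$ and each ordered pair of distinct types
$t,s\in S_k$,
\[
g(\cR)_{k,t,s}=\frac1{b_k}\,\E_{v_{-i}\sim\beta_k}
\big[t(\cR(s,v_{-i}))-s(\cR(s,v_{-i}))\big]\in[-1,1].
\]
Let $d$ be the number of components. Our target is the polyhedral cone
\[
C=\{c\in\real^d\mid\exists\pi~\forall k,t,s:~
c_{k,t,s}\leq\pi_{k,t}-\pi_{k,s}\}.
\]
This is Rochet's cyclic monotonicity condition~\cite{Roc}, and the
\emph{potential} $\pi$ plays the role of the players' utilities.

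We call $\mu\in\real^d$ a \emph{circulation} if $\mu\geq0$ and
$\sum_s\mu_{k,t,s}=\sum_s\mu_{k,s,t}$ for all $k$ and $t$. If $c$ is the point
of $C$ closest to some vector $g$, then the residual $\mu=g-c$ is a
circulation. To see this, note that $\langle\mu,c'\rangle\leq0$ for all
$c'\in C$, because $c+c'\in C$. The negative unit vectors lie in $C$, which
gives $\mu\geq0$. So do the vectors $(\pi_{k,t}-\pi_{k,s})_{k,t,s}$ and their
negatives for every $\pi$, which gives the equations. Thus, the verifier we
need receives a circulation $\mu$ and must produce a rule $\cR$ which
dominates $\cA$ and for which $\langle\mu,g(\cR)\rangle$ is at most slightly
positive.

To construct it, we lift $\mu$ to a flow between profiles. If $v$ and $u$
differ exactly in the type of player $i$, let
\[
F(v,u)=\sum_k\frac{\mu_{k,v_i,u_i}}{b_k}\,\beta_k(v_{-i}),
\]
where the sum is over the tests of player $i$ with $v_i,u_i\in S_k$. For all
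other pairs, $F(v,u)=0$. Let $\rho(v)=\sum_uF(v,u)$. The flow defines a random
walk with transition probabilities $P(v,u)=F(v,u)/\rho(v)$, which stays at $v$
if $\rho(v)=0$. We write $P\cR$ for the rule which takes one step of this walk
and then applies $\cR$. Finally, let
\[
\Phi_v(x)=\sum_uF(u,v)\big(W(u,x)-W(v,x)\big).
\]
At most $d$ arcs with positive flow enter or leave a profile in each
direction. Hence the walk can be simulated and $\Phi_v$ can be evaluated in
polynomial time. The next lemma expresses $\langle\mu,g(\cR)\rangle$ in two
ways. We use the first one to compute and the second one to prove that a good
rule exists.

\begin{lemma}\label{lem:flow}
For every circulation $\mu$ and every rule $\cR$,
\[
\langle\mu,g(\cR)\rangle=\sum_v\Phi_v(\cR(v))
=\sum_v\rho(v)\big(W(v,P\cR(v))-W(v,\cR(v))\big).
\]
Furthermore, $\sum_uF(u,v)=\rho(v)$ for all $v$, and
$\sum_v\rho(v)b(v)\leq\|\mu\|_1$.
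\end{lemma}

\begin{proof}
A test $k$ of player $i$ with $v_i\in S_k$ contributes
$\frac{\beta_k(v_{-i})}{b_k}\sum_s\mu_{k,v_i,s}$ to the outflow of $v$ and
$\frac{\beta_k(v_{-i})}{b_k}\sum_s\mu_{k,s,v_i}$ to its inflow. These amounts
are equal, so the inflow is $\rho(v)$. By the definition of the scales,
\[
\sum_v\rho(v)b(v)=\sum_{k,t,s}\mu_{k,t,s}\,
\E_{v_{-i}\sim\beta_k}\Big[\frac{b(t,v_{-i})}{b_k}\Big]\leq\|\mu\|_1 .
\]
For $v=(t,v_{-i})$ and $u=(s,v_{-i})$ we have $t(x)-s(x)=W(v,x)-W(u,x)$, and
therefore
\[
\langle\mu,g(\cR)\rangle=\sum_{v,u}F(v,u)\big(W(v,\cR(u))-W(u,\cR(u))\big).
\]
Grouping all terms by $u$ yields the first expression. For the second one,
group the terms $W(v,\cR(u))$ by $v$ and the terms $W(u,\cR(u))$ by $u$, and
use that the inflow of $u$ is $\rho(u)$.
\qed
\end{proof}

By the second expression, $\langle\mu,g(\cR)\rangle$ can only be large if a
step of the walk improves the welfare somewhere. Taking the step exactly where
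it helps preserves domination, and since the welfare is bounded, this cannot
help much for long. We make this precise by a recursion of the kind used in
optimal stopping~\cite{Sne}. Fix $\delta\in(0,1)$ and $L=\lceil1/\delta\rceil$.

\begin{lemma}\label{lem:witness}
For every circulation $\mu$ there is a rule $\cQ$ with
$\langle\mu,g(\cQ)\rangle\leq2\delta\|\mu\|_1$ and the following properties
for every profile $v$.
\begin{enumerate}
\item[(a)] There is an index $\tau\in\{0,\dots,L\}$, which is a function of
the random walk $v=v^0,v^1,\dots,v^L$, such that $\cQ(v)$ is the distribution
of $\cA(v^\tau)$.
\item[(b)] Either $\tau$ is identically $0$, or
$W(v,\cQ(v))>W(v,\cA(v))+\delta b(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cQ_0=\cA$ and
\[
\cQ_{j+1}(v)=\begin{cases}
P\cQ_j(v)&\text{if }W(v,P\cQ_j(v))>W(v,\cQ_j(v))+\delta b(v),\\
\cQ_j(v)&\text{otherwise.}
\end{cases}
\]
By induction, $\cQ_j$ satisfies (a) with an index $\tau\leq j$ which depends
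on the first $j$ steps. In the second case the index is unchanged. In the
first case it is one plus the index which $\cQ_j$ selects on the walk
$v^1,\dots,v^{j+1}$. Property (b) holds because the welfare at $v$ never
decreases, and it grows by more than $\delta b(v)$ whenever the first case
applies.

Now let $\Psi_j=\sum_v\rho(v)W(v,\cQ_j(v))$, which lies in $[0,\|\mu\|_1]$ by
lemma~\ref{lem:flow}. In both cases
$W(v,P\cQ_j(v))\leq W(v,\cQ_{j+1}(v))+\delta b(v)$, so the same lemma gives
\[
\langle\mu,g(\cQ_j)\rangle\leq\Psi_{j+1}-\Psi_j+\delta\|\mu\|_1 .
\]
The average of the right-hand side over $j=0,\dots,L-1$ is at most
$(1/L+\delta)\|\mu\|_1$. Hence one of these rules $\cQ_j$ has all required
properties.
\qed
\end{proof}

A direct evaluation of $\cQ$ would need $L$ nested levels of simulation, which
takes exponential time. However, $\cQ$ never has to be evaluated. By (a), it
only selects an outcome from a single short walk. By the first expression of
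lemma~\ref{lem:flow}, the quality of such a selection is measured by the known
function $\Phi_v$, separately for each profile. Algorithm~\ref{alg:verifier}
therefore samples some walks and computes the best lottery over all outcomes
found on them, subject to not losing welfare. We denote the resulting rule by
$\cR_\mu$.

\begin{algorithm}
\caption{Verifier for a Circulation}\label{alg:verifier}
\begin{algorithmic}
\Require a profile $v$, a circulation $\mu$, a precision $\delta$
\Ensure an outcome drawn from $\cR_\mu(v)$
\State $L\gets\lceil\delta^{-1}\rceil,~M\gets\lceil\delta^{-3}\rceil$
\For{$a=1,\dots,M$}
  \State sample a walk $v=v^{a,0},v^{a,1},\dots,v^{a,L}$ according to $P$
  \State $x^{a,l}\gets\cA(v^{a,l})$ for $l=0,\dots,L$, each with fresh coins
\EndFor
\State $\theta\gets\frac1M\sum_aW(v,x^{a,0})$
\State $\lambda\gets$ a distribution over the $x^{a,l}$ minimizing
$\Phi_v(\lambda)$ subject to $W(v,\lambda)\geq\theta$
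\State \Return an outcome drawn from $\lambda$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:verifier}
For every circulation $\mu$, the rule $\cR_\mu$ dominates $\cA$ and satisfies
$\langle\mu,g(\cR_\mu)\rangle\leq4\delta\|\mu\|_1$.
\end{theorem}

\begin{proof}
The uniform distribution over $x^{1,0},\dots,x^{M,0}$ is feasible for the
linear program. Since $\E[\theta]=W(v,\cA(v))$, the rule dominates $\cA$.

Fix $v$ and take $\cQ$ from lemma~\ref{lem:witness}. Let $\tau_a$ be the index
selected on walk $a$, and let $\sigma$ be the uniform distribution over the
$M$ outcomes $x^{a,\tau_a}$. By (a), $\E[\Phi_v(\sigma)]=\Phi_v(\cQ(v))$. If
$\tau$ is identically $0$, then $\sigma$ is always feasible. Otherwise,
\[
W(v,\sigma)-\theta=\frac1M\sum_{a=1}^M\big(W(v,x^{a,\tau_a})-W(v,x^{a,0})\big)
\]
is an average of independent variables in $[-b(v),b(v)]$ whose mean exceeds
$\delta b(v)$ by (b). By Chebyshev's inequality, $\sigma$ is infeasible with
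probability at most $1/(M\delta^2)\leq\delta$.

If $\sigma$ is feasible, then $\Phi_v(\lambda)\leq\Phi_v(\sigma)$. In any
case, both values lie between $-\rho(v)b(v)$ and $\sum_uF(u,v)b(u)$. Taking
expectations,
\[
\Phi_v(\cR_\mu(v))\leq\Phi_v(\cQ(v))
+\delta\Big(\rho(v)b(v)+\sum_uF(u,v)b(u)\Big).
\]
Summed over all $v$, the term in parentheses equals $2\sum_v\rho(v)b(v)$.
Lemmas~\ref{lem:flow} and~\ref{lem:witness} now give
$\langle\mu,g(\cR_\mu)\rangle\leq\langle\mu,g(\cQ)\rangle+2\delta\|\mu\|_1
\leq4\delta\|\mu\|_1$.
\qed
\end{proof}

With this verifier, algorithm~\ref{alg:eps} follows the residual iteration
of~\cite{KFB}, using the step sizes of~\cite{Bla}. In each iteration it draws
an unbiased estimate of the gain vector of $\cR_{\mu^j}$, adds it to a running
average and computes the new residual. The projection onto $C$ is a convex
quadratic program in $c$ and $\pi$, which can be solved in polynomial
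time~\cite{KTK}. The reported profile is only used in the last line. We denote
the resulting rule, including all its sampling, by $\cB$.

\begin{algorithm}
\caption{Truthfulness with Epsilon Precision}\label{alg:eps}
\begin{algorithmic}
\Require a profile $v$, a list of tests, a precision $\epsilon\in(0,1]$
\Ensure a potential $\pi$ and an outcome drawn from $\cB(v)$
\State $\delta\gets\epsilon^2/(8d),~N\gets\lceil2d\epsilon^{-2}\rceil,~
\bar g^0\gets0,~c^0\gets0,~\mu^0\gets0$
\For{$j=0,\dots,N-1$}
  \ForAll{tests $k$, with player $i$, and types $s\in S_k$}
    \State draw $u_{-i}$ from $\beta_k$ and $x$ from $\cR_{\mu^j}(s,u_{-i})$
    \State $\hat g^{j}_{k,t,s}\gets(t(x)-s(x))/b_k$ for all
    $t\in S_k\setminus\{s\}$
  \EndFor
  \State $\bar g^{j+1}\gets\frac j{j+1}\bar g^j+\frac1{j+1}\hat g^{j}$
  \State $c^{j+1}\gets\operatorname*{arg\,min}_{c\in C}\|\bar g^{j+1}-c\|_2,~
  \mu^{j+1}\gets\bar g^{j+1}-c^{j+1}$
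\EndFor
\State $\pi\gets$ a potential of $c^N$ with $\min_t\pi_{k,t}=0$ for every
test $k$
\State \Return $\pi$ and an outcome of $\cR_{\mu^j}(v)$ for a uniform
$j\in\{0,\dots,N-1\}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:eps}
Algorithm~\ref{alg:eps} runs in polynomial time and makes
$O(d^6\epsilon^{-10})$ calls to $\cA$. The rule $\cB$ dominates $\cA$, and for
all tests $k$ and distinct $t,s\in S_k$
\begin{align}
g(\cB)_{k,t,s}&\leq\E[\pi_{k,t}]-\E[\pi_{k,s}]+\epsilon,\label{eq:ic}\\
\E[\pi_{k,t}]&\leq\E_{v_{-i}\sim\beta_k}[t(\cB(t,v_{-i}))]/b_k+\epsilon.
\label{eq:pay}
\end{align}
\end{theorem}

\begin{proof}
Algorithm~\ref{alg:verifier} is run at most $Nd+1$ times, and each run makes
$O(\delta^{-4})$ calls. Every residual $\mu^j$ is a circulation. Hence $\cB$
is a mixture of rules which dominate $\cA$, and it dominates $\cA$ itself.

Since $\frac j{j+1}c^j$ lies in $C$, the new residual satisfies
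\[
(j+1)^2\|\mu^{j+1}\|_2^2\leq\|j\mu^j+\hat g^j\|_2^2
\leq j^2\|\mu^j\|_2^2+2j\langle\mu^j,\hat g^j\rangle+d .
\]
Since $0\in C$, we have $\|\mu^j\|_2\leq\|\bar g^j\|_2\leq\sqrt d$ and thus
$\|\mu^j\|_1\leq d$. Given the earlier iterations, $\hat g^j$ has mean
$g(\cR_{\mu^j})$, so theorem~\ref{thm:verifier} yields
$\E\langle\mu^j,\hat g^j\rangle\leq4\delta d$. Summing over $j$ and dividing
by $N^2$,
\[
\E\|\mu^N\|_2^2\leq4\delta d+\frac dN\leq\epsilon^2,
\]
and consequently $\E\|\mu^N\|_2\leq\epsilon$. Furthermore,
$g(\cB)=\E[\bar g^N]$ by the uniform choice of $j$. Taking expectations in
$\bar g^N_{k,t,s}\leq\pi_{k,t}-\pi_{k,s}+\|\mu^N\|_2$ proves~\eqref{eq:ic}.

For~\eqref{eq:pay}, let $a\geq0$ be the average of $t(x)/b_k$ over the $N$
outcomes drawn for test $k$ and type $t$. Either $\pi_{k,t}=0$, or
$\pi_{k,s'}=0$ for some $s'\neq t$, in which case
\[
\pi_{k,t}\leq-c^N_{k,s',t}\leq-\bar g^N_{k,s',t}+\|\mu^N\|_2
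\leq a+\|\mu^N\|_2 .
\]
Thus $\pi_{k,t}\leq a+\|\mu^N\|_2$ always holds, and the claim follows by
taking expectations.
\qed
\end{proof}

One test per player is enough to turn this rule into a mechanism.

\begin{corollary}\label{cor:eps}
Suppose each player has at most $m$ types, with values in $[0,1]$. Every
algorithm $\cA$ can be converted into an $\epsilon$-BIC, individually rational
mechanism which dominates $\cA$ and runs in time polynomial in $n$, $m$ and
$1/\epsilon$. The expected payment of every type is at least $-\epsilon$.
\end{corollary}

\begin{proof}
Using~\eqref{eq:tv}, compute an estimate $\hat D$ at expected distance at most
$\epsilon/4$ from $D$. For each player $i$ with at least two types, use the
test with type set $T_i$, distribution $\hat D_{-i}$ and scale $n$. Run
algorithm~\ref{alg:eps} with precision $\epsilon/(2n)$. If such a player
reports $s$ and the outcome is $x$, charge $s(x)-n\pi_{i,s}$. Other players
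pay nothing.

A truthful player of type $t$ has utility $n\pi_{i,t}\geq0$. Against
$\hat D_{-i}$, reporting $s$ yields the expected utility
$n(g(\cB)_{i,t,s}+\E[\pi_{i,s}])$, which is at most
$n\E[\pi_{i,t}]+\epsilon/2$ by~\eqref{eq:ic}. By~\eqref{eq:pay}, the expected
payment is at least $-\epsilon/2$. The potential does not depend on the
reports, and both $t(x)-s(x)$ and $t(x)$ lie in $[-1,1]$. Hence, on average
over $\hat D$, passing to $D$ changes each bound by at most $\epsilon/2$.
\qed
\end{proof}


\section{Exact Truthfulness}

The second part of our reduction removes the remaining error. As
in~\cite{KFB}, we give up a small share of the convex combination and use it
for a correction. Here the correction is a mechanism which makes lying
strictly unprofitable, a device known from the stair algorithm of Hartline and
Lucier~\cite{HL} and from~\cite{NST}. It is easy to apply if outcomes which
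distinguish the types are given. We call the types \emph{$\gamma$-separated}
if for any two types $s\neq t$ of a player we know outcomes $x,y\in X$ such
that $t(x)-t(y)$ and $s(x)-s(y)$ differ by at least $\gamma$.

\begin{theorem}\label{thm:separated}
If the types in corollary~\ref{cor:eps} are $\gamma$-separated, there is a
BIC, individually rational mechanism whose welfare is at least
$(1-\epsilon)W(v,\cA(v))$ on every profile $v$. It runs in time polynomial in
$n$, $m$, $1/\gamma$ and $1/\epsilon$.
\end{theorem}

\begin{proof}
With probability $1-\epsilon$, run the mechanism of corollary~\ref{cor:eps}
with precision $\epsilon\gamma^2/(4nm^2)$. Otherwise, choose uniformly among
the at most $nm^2$ combinations of a player and two of the player's types,
take the corresponding outcomes $x,y$, and draw $q$ uniformly from $[-1,1]$.
Offer $x$ at price $\max\{q,0\}$ and $y$ at price $\max\{-q,0\}$, and select
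the offer which this player's reported type prefers. One offer is free, and no
player can gain by lying. If the chosen types are $s$ and $t$, then reporting
$s$ instead of $t$ selects the wrong offer whenever $q$ lies strictly between
$s(x)-s(y)$ and $t(x)-t(y)$. The expected loss is at least
$\frac12\int_0^\gamma z\,dz=\gamma^2/4$. Overall, a lie costs at least
$\epsilon\gamma^2/(4nm^2)$, which offsets its gain in the first mechanism.
\qed
\end{proof}

For single-parameter problems we want more. No outcomes should have to be
given in advance, and the running time should depend on $\log H$ instead of
$H$. From now on, $\cA$ is a normalized $\alpha$-approximation. In particular,
\begin{equation}\label{eq:opt}
\OPT(v)\geq\|v\|_\infty/\alpha .
\end{equation}
We first recall that it suffices to construct a monotone rule. The following
lemma combines Myerson's payments~\cite{Mye} with the sampling method of
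Archer et al.~\cite{APTT}.

\begin{lemma}\label{lem:payments}
Let $\cR$ be a rule on $[0,H]^n$. There are individually rational payments,
computed with $n$ additional runs of $\cR$, with the following property. If
$y(t)=\E_{v_{-i}\sim\beta}[\cR(t,v_{-i})_i]$ is non-decreasing for some
distribution $\beta$, then against $\beta$ truthful reporting is optimal for
player $i$ and the expected payment is non-negative.
\end{lemma}

\begin{proof}
Let $x$ be the outcome. Draw $z$ uniformly from $[0,v_i]$ and $x'$ from
$\cR(z,v_{-i})$, and charge $v_i(x_i-x'_i)$. A truthful player has utility
$v_ix_i'\geq0$. The expected payment for report $s$ is
$sy(s)-\int_0^sy(z)\,dz\geq0$. Hence type $t$ loses
$\int_s^t(y(z)-y(s))\,dz\geq0$ by reporting $s$.
\qed
\end{proof}

Fix $\epsilon\in(0,1]$ and let $\eta=\epsilon/10$. We round all values down to
the grid $Z=\{z_0,\dots,z_m\}$, where $z_0=0$, $z_l=(1+\eta)^{l-1}$ for
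$l\geq1$, and $z_m\leq H<(1+\eta)z_m$. Thus $m=O(1+\eta^{-1}\log H)$. The
error in theorem~\ref{thm:eps} is relative to the total welfare, which makes
it too large for a player whose value is far below the highest one. The next
lemma deals with such values by redrawing them from the prior, in the manner
of~\cite{HL}. Since they are negligible, this does not harm the worst case.

\begin{lemma}\label{lem:near}
Given $\zeta\in(0,1)$ and sample access to a product distribution $D'$ on
$Z^n$, there is a rule $\cB'$, running in time polynomial in $n$, $m$,
$\alpha$, $1/\eta$ and $1/\zeta$, with the following properties.
\begin{enumerate}
\item[(a)] $W(v,\cB'(v))\geq(1-2\eta)\OPT(v)/\alpha$ for all $v\in Z^n$.
\item[(b)] For every player $i$, the function
$y_i(t)=\E_{v_{-i}\sim D'_{-i}}[\cB'(t,v_{-i})_i]$ satisfies
$y_i(s)\leq y_i(t)+\zeta$ for all $s<t$ in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
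Let $\kappa=\eta/(n\alpha^2)$ and $b(v)=n\|v\|_\infty$. Using~\eqref{eq:tv},
the rule first computes an estimate $\hat D$ at expected distance at most
$\zeta/4$ from $D'$. Let $\beta_i^h$ be $\hat D_{-i}$ conditioned on
$\|v_{-i}\|_\infty=h$, for every $h\in Z$ which has positive probability. This
distribution is easy to evaluate and to sample, because it becomes a product
distribution once the first player with value $h$ is fixed. For all such $i$
and $h$ and all $s<t$ in $Z$ with $t\geq\kappa h$, we form the test with type
set $\{s,t\}$, distribution $\beta_i^h$ and scale $nt/\kappa$. The scale is
admissible since $\max\{t,h\}\leq t/\kappa$. Let $\cB$ be the rule of
theorem~\ref{thm:eps} for these at most $n(m+1)^3$ tests and the precision
$\epsilon_0=\zeta\eta\kappa/(8n)$.

Call player $j$ \emph{small} in profile $v$ if $v_j<\kappa\|v\|_\infty$. The
rule $\cB'$ independently replaces the value of each small player $j$ by a
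draw from $\hat D_j$ conditioned on being less than $\kappa\|v\|_\infty$, or
by $0$ if this event has probability zero. It then runs $\cB$ on the resulting
profile $\tilde v$.

By~\eqref{eq:opt}, the distance $\Delta=\|v-\tilde v\|_1$ is at most
$n\kappa\|v\|_\infty\leq\eta\OPT(v)/\alpha$. Since $\cB$ dominates $\cA$ and
$X\subseteq[0,1]^n$, property (a) follows from
\[
W(v,\cB(\tilde v))\geq W(\tilde v,\cB(\tilde v))-\Delta
\geq\frac{\OPT(\tilde v)}\alpha-\Delta\geq\frac{\OPT(v)}\alpha-2\Delta .
\]

For (b), fix $\hat D$ and $i$, and let
$y^h(t)=\E_{v_{-i}\sim\beta_i^h}[\cB(t,v_{-i})_i]$. Adding the two
inequalities~\eqref{eq:ic} of a test cancels the potential and gives
$(t-s)(y^h(s)-y^h(t))\leq2\epsilon_0nt/\kappa$. As $t-s\geq\eta t/2$,
\begin{equation}\label{eq:pair}
y^h(s)\leq y^h(t)+\zeta/2\qquad\text{whenever }s<t\text{ and }t\geq\kappa h .
\end{equation}
Define $f^h(t)=y^h(t)$ for $t\geq\kappa h$. For $t<\kappa h$, let $f^h(t)$ be
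the expectation of $y^h(s')$, where $s'$ is the replacement value of player
$i$ for the threshold $\kappa h$. Now consider $s<t$. If $t<\kappa h$, then
$f^h(s)=f^h(t)$. Otherwise $f^h(s)$ is an average of values $y^h(s')$ with
$s'<t$. In both cases $f^h(s)\leq f^h(t)+\zeta/2$, by~\eqref{eq:pair}.

It remains to relate $f^h$ to $\cB'$. Let $v=(t,v_{-i})$ with
$v_{-i}\sim\hat D_{-i}$, and condition on $\|v\|_\infty$, the set of small
players and the values of all players who are not small. The maximum is
attained by a player who is not small. Hence this information only restricts
each small player $j\neq i$ to values below $\kappa\|v\|_\infty$, and $\cB'$
redraws these values from their conditional distribution. Therefore
$\tilde v_{-i}$ is again distributed as $\hat D_{-i}$, and
$h=\|\tilde v_{-i}\|_\infty$ satisfies $\max\{t,h\}=\|v\|_\infty$. It follows
that player $i$ is small if and only if $t<\kappa h$, and that the threshold
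is $\kappa h$ in this case. Thus the expected allocation of player $i$ against
$\hat D_{-i}$ is $\E_h[f^h(t)]$, where the distribution of $h$ does not depend
on $t$. This proves (b) for $\hat D$ with error $\zeta/2$. On average over
$\hat D$, passing to $D'$ changes each of the two allocations by at most
$\zeta/4$.
\qed
\end{proof}

To correct the error $\zeta$ for player $i$, we need two outcomes which treat
this player differently. As in~\cite{KFB}, the unit vectors supply one of
them, since $\cA(e^i)$ allocates at least $1/\alpha$ to $i$ in expectation. We
call an outcome $x$ \emph{low} for $i$ if $x_i<(1-\eta)/\alpha$. In a packing
problem the origin is low for everyone. In general, however, $\cA$ may reveal
low outcomes only on profiles which are too rare to be found by sampling.

Algorithm~\ref{alg:exact} resolves this by ignoring a player's report until a
low outcome for the player is known. This is harmless, because an outcome
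which is not low for $i$ already gives $i$ almost a $1/\alpha$ share of the
largest possible allocation. The algorithm maintains a partition of the
players into three sets. The players in $U$ are ignored. For each player $j$
in $J$ a low outcome $o^j$ is known, but the report has not been read yet. The
reports of the players in $I$ have been read and are treated as constants.
Before reading the reports of $J$, the algorithm rehearses on samples to check
that new low outcomes are unlikely. If one still appears on the actual
reports, the players of $J$ move to $I$ and the process continues. This event
is rare enough for the correction to cover it.

\begin{algorithm}[t]
\caption{From Approximate to Exact Truthfulness}\label{alg:exact}
\begin{algorithmic}
\Require a profile $v$ which has been rounded down to $Z^n$
\Ensure an outcome in $X$
\State $R\gets\lceil(n+1)/\eta\rceil,~\zeta\gets\eta/(2nm\alpha R),~
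r\gets\lceil2nR/\zeta\rceil$
\State $I\gets\emptyset,~J\gets\emptyset,~U\gets\{1,\dots,n\}$
\Loop
  \State $D'\gets$ the rounded prior, with values fixed to $v_j$ on $I$ and
  to $0$ on $U$
  \State $\cB'\gets$ the rule of lemma~\ref{lem:near} for $D'$ and $\zeta$
  \ForAll{$i\in J$ and $t\in Z$}\Comment{rehearsal}
    \State run $\cB'(t,u_{-i})$ for $r$ independent samples
    $u_{-i}\sim D'_{-i}$
  \EndFor
  \If{one of these outcomes, $x$, is low for some $j\in U$}
    \State $o^j\gets x,~J\gets J\cup\{j\},~U\gets U\setminus\{j\}$
  \Else
    \If{a coin with success probability $1/R$ succeeds}\Comment{correction}
      \State draw $i\in\{1,\dots,n\}$ and $l\in\{1,\dots,m\}$ uniformly
      \State \Return $o^i$ if $i\in J$ and $v_i<z_l$, and $\cA(e^i)$ otherwise
    \EndIf
    \State $w\gets v$ with the values of $U$ set to $0$
    \State run $\cB'(w)$ independently $R$ times\Comment{trials}
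    \If{one of these outcomes, $x$, is low for some $j\in U$}
      \State $o^j\gets x,~I\gets I\cup J,~J\gets\{j\},~U\gets U\setminus\{j\}$
    \Else
      \State \Return the outcome of a fresh run of $\cB'(w)$
      \Comment{final run}
    \EndIf
  \EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $\cA$ be a normalized $\alpha$-approximation for a single-parameter
problem with independent values in $\{0\}\cup[1,H]$. With the payments of
lemma~\ref{lem:payments}, algorithm~\ref{alg:exact} is a BIC, individually
rational mechanism whose welfare is at least $\OPT(v)/(\alpha(1+\epsilon))$ on
every profile $v$. It runs in time polynomial in $n$, $\alpha$, $1/\epsilon$
and $\log H$.
\end{theorem}

\begin{proof}
Each iteration either returns or removes a player from $U$, so there are at
most $n+1$ iterations. This gives the running time. The result is an outcome
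of $\cA$ and therefore feasible. Every run of $\cB'$ repeats all of its
internal sampling, so different runs are independent. We will use twice that
$q(1-q)^a\leq1/a$ for all $q\in[0,1]$ and $a\geq1$.

We begin with the welfare. Let $v$ be the rounded profile. In an iteration
which reaches the trials, let $q$ be the probability that $\cB'(w)$ is low for
some player in $U$. By lemma~\ref{lem:near}(a) and
$\OPT(v)\leq\OPT(w)+\sum_{j\in U}v_j$, a final run in this iteration has
expected welfare at least
\[
\frac{1-2\eta}\alpha\OPT(w)+(1-q)\frac{1-\eta}\alpha\sum_{j\in U}v_j
\geq(1-q)\frac{1-2\eta}\alpha\OPT(v).
\]
The trials lead to a final run with probability $(1-q)^R$. Let $q^*$ be the
value of $q$ at the final run, and $0$ if the algorithm ends with a
correction. Each iteration contributes at most $\max_qq(1-q)^R\leq1/R$ to
$\E[q^*]$, so $\E[q^*]\leq(n+1)/R\leq\eta$. The probability of ending with a
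correction is also at most $(n+1)/R\leq\eta$. Hence the expected welfare is at
least $(1-2\eta)^2\OPT(v)/\alpha$. Rounding loses another factor of at most
$1+\eta$, and
\[
\frac{(1-2\eta)^2}{1+\eta}\geq1-5\eta=1-\frac\epsilon2\geq\frac1{1+\epsilon}.
\]

By lemma~\ref{lem:payments}, it remains to prove that the expected allocation
of each player $i$ is non-decreasing when the other values are drawn from the
prior. Fix $s<t$ in $Z$ and compare the executions for these two reports. They
are identical as long as $i$ is in $U$, and they return the same outcome if
$i$ never leaves $U$. So we condition on the history up to the moment at which
$i$ enters $J$. Call the first subsequent iteration whose rehearsal finds no
outcome which is low for a player in $U$ \emph{decisive}. It is one of the
next $n$ iterations. The report of $i$ is not read before the end of its
rehearsal, so the two executions agree up to that point.

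For an iteration with $i\in J$, let $q_t$ be the probability that a single
rehearsal run for $i$ and $t$ is low for some player in $U$. This number is
determined by the state at the start of the iteration, and the rehearsal finds
no such outcome with probability at most $(1-q_t)^r$. Summing over the at most
$n$ candidates, the value $q_t^*$ in the decisive iteration satisfies
\begin{equation}\label{eq:rare}
\E[q_t^*]\leq n\max_qq(1-q)^r\leq\frac nr\leq\frac\zeta{2R}.
\end{equation}
The same bound holds for $q_s^*$.

Now condition also on the history up to the end of the decisive rehearsal.
Only reports from $I$ have been read, so the values of the players in
$J\setminus\{i\}$ are still independent and follow the rounded prior. In other
words, $w_{-i}$ is distributed as $D'_{-i}$. We consider the two results of
the coin.

In a correction, the report of $i$ only matters if $i$ is drawn. If in
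addition $s<z_l\leq t$, which altogether has probability at least $1/(nm)$,
then report $s$ leads to $o^i$ and report $t$ leads to $\cA(e^i)$. Otherwise
both reports have the same effect. Thus the correction favors $t$ by at least
$\eta/(nm\alpha)=2R\zeta$.

If there is no correction, imagine that the fresh run of $\cB'(w)$ is
performed regardless of the trials. For report $t$, it allocates $y_i(t)$ to
player $i$ in expectation, with $y_i$ as in lemma~\ref{lem:near}. It is the
actual result unless a trial is low for a player in $U$. Each trial is
distributed like a rehearsal run for $i$ and $t$, so by the union bound this
exception has probability at most $Rq_t^*$. As allocations lie in $[0,1]$, the
expected allocation is within $Rq_t^*$ of $y_i(t)$, whatever the later
iterations do. The same holds for $s$.

By lemma~\ref{lem:near}(b) and~\eqref{eq:rare}, the expected allocation for
report $t$ therefore exceeds the one for report $s$ by at least
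\[
\frac1R\cdot2R\zeta-\zeta-R\,\E[q_s^*+q_t^*]\geq2\zeta-\zeta-\zeta=0 .
\]
\qed
\end{proof}

For binary outcomes and a deterministic algorithm, the dependence of the
running time on $\alpha$ disappears. In this case $\cA(e^i)$ serves player
$i$, so the best of the outcomes $\cA(v),\cA(e^1),\dots,\cA(e^n)$ is a
normalized $\min\{\alpha,n\}$-approximation.

Finally, theorem~\ref{thm:eps} does not use independence, and it permits
several beliefs for the same player. For a polynomially bounded range of
values, this also covers correlated priors. Here BIC means that for every type
$t$ of positive probability, truthful reporting is optimal against the prior
conditioned on $v_i=t$.

\begin{corollary}\label{cor:correlated}
Let $\cA$ be a normalized $\alpha$-approximation and let $0\in X$. Let the
prior be any distribution on $\{0,1,\dots,H\}^n$ whose conditional
distributions given $v_i=t$ can be sampled and evaluated efficiently. Then
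there is a BIC, individually rational mechanism with worst-case ratio
$\alpha(1+\epsilon)$ which runs in time polynomial in $n$, $H$, $\alpha$ and
$1/\epsilon$.
\end{corollary}

\begin{proof}
For each player and each of the player's conditional distributions, form a
test with type set $\{0,\dots,H\}$ and scale $nH$. With probability
$1-\epsilon/2$, run algorithm~\ref{alg:eps} with precision
$\epsilon/(4n^2H^2\alpha)$. Adding the inequalities~\eqref{eq:ic} for $(t,s)$
and $(s,t)$ shows that, under each tested distribution, a higher report lowers
the expected allocation by at most $\epsilon/(2nH\alpha)$. With probability
$\epsilon/2$, draw a player $i$ and $l\in\{1,\dots,H\}$ uniformly, and return
$\cA(e^i)$ if $v_i\geq l$ and the origin otherwise. This favors a higher
report by at least $\frac\epsilon2\cdot\frac1{nH\alpha}$. Hence the combined
rule, extended to real values by rounding down, is monotone under every
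conditional distribution. The payments of lemma~\ref{lem:payments} do not
depend on the distribution, so the mechanism is BIC. Its welfare is at least
$(1-\epsilon/2)\OPT(v)/\alpha\geq\OPT(v)/(\alpha(1+\epsilon))$ on every
profile.
\qed
\end{proof}


\begin{thebibliography}{99}

\bibitem{APTT} Archer, A., Papadimitriou, C., Talwar, K., Tardos, \'E.:
An approximate truthful mechanism for combinatorial auctions with single
parameter agents. In: SODA (2003)

\bibitem{BLP} Babaioff, M., Lavi, R., Pavlov, E.:
Single-value combinatorial auctions and algorithmic implementation in
undominated strategies. J. ACM 56(1) (2009)

\bibitem{BH} Bei, X., Huang, Z.:
Bayesian incentive compatibility via fractional assignments. In: SODA (2011)

\bibitem{Bla} Blackwell, D.:
An analog of the minimax theorem for vector payoffs. Pacific J. Math. 6(1)
(1956)

\bibitem{CDW} Cai, Y., Daskalakis, C., Weinberg, S.M.:
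Understanding incentives: Mechanism design becomes algorithm design.
In: FOCS (2013)

\bibitem{CIL} Chawla, S., Immorlica, N., Lucier, B.:
On the impossibility of black-box transformations in mechanism design.
arXiv:1109.2067. Conference version in: STOC (2012)

\bibitem{DHKN} Dughmi, S., Hartline, J., Kleinberg, R., Niazadeh, R.:
Bernoulli factories and black-box reductions in mechanism design.
In: STOC (2017)

\bibitem{DR} Dughmi, S., Roughgarden, T.:
Black-box randomized reductions in algorithmic mechanism design.
SIAM J. Comput. 43(1) (2014)

\bibitem{GLT} Gergatsouli, E., Lucier, B., Tzamos, C.:
The complexity of black-box mechanism design with priors. In: EC (2019)

\bibitem{HKM} Hartline, J.D., Kleinberg, R., Malekian, A.:
Bayesian incentive compatibility via matchings. In: SODA (2011)

\bibitem{HL} Hartline, J.D., Lucier, B.:
Bayesian algorithmic mechanism design. In: STOC (2010). arXiv:0909.4756

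\bibitem{HWZ} Huang, Z., Wang, L., Zhou, Y.:
Black-box reductions in mechanism design. In: APPROX (2011)

\bibitem{KTK} Kozlov, M.K., Tarasov, S.P., Khachiyan, L.G.:
The polynomial solvability of convex quadratic programming.
USSR Comput. Math. Math. Phys. 20(5) (1980)

\bibitem{KFB} Kraft, D., Fadaei, S., Bichler, M.:
Fast convex decomposition for truthful social welfare approximation.
In: WINE (2014)

\bibitem{LS} Lavi, R., Swamy, C.:
Truthful and near-optimal mechanism design via linear programming.
J. ACM 58(6) (2011)

\bibitem{Mye} Myerson, R.B.:
Optimal auction design. Math. Oper. Res. 6(1) (1981)

\bibitem{NR} Nisan, N., Ronen, A.:
Computationally feasible VCG mechanisms. J. Artif. Intell. Res. 29 (2007)

\bibitem{NST} Nissim, K., Smorodinsky, R., Tennenholtz, M.:
Approximately optimal mechanism design via differential privacy.
In: ITCS (2012)

\bibitem{PS} Pass, R., Seth, K.:
On the impossibility of black-box transformations in mechanism design.
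In: SAGT (2014)

\bibitem{Roc} Rochet, J.C.:
A necessary and sufficient condition for rationalizability in a quasi-linear
context. J. Math. Econ. 16(2) (1987)

\bibitem{Sne} Snell, J.L.:
Applications of martingale system theorems. Trans. Amer. Math. Soc. 73 (1952)

\bibitem{Suk} Suksompong, W.:
On black-box transformations in downward-closed environments.
arXiv:1707.00230 (2017)

\end{thebibliography}

\end{document}
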